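\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{sectsty}
\sectionfont{\Large\sc\centering}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Hypersurfaces that are almost maximally far from ruled}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X_d\subset\PP^{n+1}$ be a very general complex hypersurface of degree $d$, with $n\geq3$ and $d\geq4\lceil\log_2(n+1)\rceil+28$. We prove that every dominant generically finite rational map from $X_d$ to a ruled variety or to a conic bundle has degree at least $d-5$. Projection from a point of $X_d$ has degree $d-1$, so this determines the degree of irrationality up to an error of four. For $d\equiv2\pmod{16}$ we reduce the error to one. In the Fano range the bounds of Chen--Stapleton and Fiammengo are at most $\sqrt d+1$. The proof uses differential forms in characteristic two and a divisibility property of families of secant lines.
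\end{abstract}

\section{Introduction}

For a variety $X$ of dimension $n$, let $irr(X)$, $irr_{rul}(X)$ and $irr_{con}(X)$ be the least degree of a dominant generically finite rational map from $X$ to $\PP^n$, to a ruled variety and to a conic bundle, respectively. For a smooth hypersurface $X_d\subset\PP^{n+1}_{\mathbb C}$ of degree $d\geq2$, projection from one of its points gives
\[
irr_{con}(X_d)\leq irr_{rul}(X_d)\leq irr(X_d)\leq d-1 .
\]
Assume from now on that $X_d$ is very general and that $n\geq3$. Building on work of Bastianelli--Cortini--De Poi \cite{BCD}, Bastianelli--De Poi--Ein--Lazarsfeld--Ullery \cite{BDELU} proved that $irr(X_d)=d-1$ for $d\geq2n+1$. Their argument needs the canonical bundle to be positive, so it does not apply in the Fano range $d\leq n+1$.

In that range Koll\'ar \cite{Kol95} used differential forms on a reduction modulo $p$ to prove that $X_d$ is not ruled for $d\geq2\lceil(n+3)/3\rceil$. Chen--Stapleton \cite{CS} turned this into a lower bound for $irr_{rul}(X_d)$, and raised the question whether a linear bound holds. Fiammengo \cite[Thm.~1.1]{Fia} recently sharpened their result to
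\begin{equation}\label{eq:fia}
irr_{rul}(X_d)\geq\max_{p\leq d\ \text{prime}}\min\Big\{p,\ (p+1)\Big\lfloor\frac dp\Big\rfloor-n\Big\},
\end{equation}
and proved the same bound for $irr_{con}(X_d)$ with $p$ odd \cite[Thm.~1.2]{Fia}. The right hand side of \eqref{eq:fia} is at most $\sqrt d+1$ if $d\leq n+1$, and it gives no information if $d\leq2n/3$. Stable irrationality is known for all $d\geq4$ by work of Totaro \cite{Tot}, Schreieder \cite{Sch}, Hotchkiss \cite{Hot}, B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} and others. For the invariants above, this yields $irr(X_d)\geq2$.

We show that projection from a point is optimal up to an absolute constant as soon as $d$ exceeds a logarithmic function of $n$.

\begin{theorem}\label{thm:main}
Let $X_d\subset\PP^{n+1}_{\mathbb C}$ be a very general hypersurface of degree $d$, where $n\geq3$ and
\[
d\geq4\lceil\log_2(n+1)\rceil+28 .
\]
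Then
\[
d-5\leq irr_{con}(X_d)\leq irr_{rul}(X_d)\leq irr(X_d)\leq d-1 .
\]
The lower bound can be replaced by $d-4$ if $d$ is even, and by $d-2$ if $d\equiv2\pmod{16}$.
\end{theorem}

For example, if $d=82$ and $3\leq n\leq8191$, then each of the three invariants is $80$ or $81$. The first step of the proof gives a weaker bound with no condition on $d$.

\begin{theorem}\label{thm:log}
Let $X_d\subset\PP^{n+1}_{\mathbb C}$ be a very general hypersurface of degree $d$, where $n\geq3$. Then
\[
irr_{rul}(X_d)\geq irr_{con}(X_d)\geq d-\lceil\log_2(n+1)\rceil-4 .
\]
In particular $X_d$ is neither ruled nor birational to a conic bundle if $d\geq\lceil\log_2(n+1)\rceil+6$.
\end{theorem}

Both theorems hold whenever the coefficients of $X_d$ are algebraically independent over $\mathbb Q$. One would like to know that $irr_{rul}(X_d)=d-1$, and we do not prove this. In small dimension \eqref{eq:fia} can be stronger than our bounds, for instance for quartic fourfolds.

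We follow Koll\'ar in reducing to positive characteristic, but we always take $p=2$. The special fibre is modelled on a Pfister form, as in Schreieder's work \cite{Sch}, and this is where the logarithm comes from. The term $p$ in \eqref{eq:fia} is there to exclude inseparable maps. We treat such maps directly, by duality on regular curves over imperfect fields. This proves Theorem~\ref{thm:log}. It also shows that the fibres of a map of degree $b\leq d$ on the special fibre lie on lines, as they do in \cite{BCD,BDELU}.

It remains to bound the number $d-b$ of residual points on these lines. In \cite{BCD,BDELU} one uses that a single line of the family passes through a general point of $\PP^{n+1}$. We only prove that the number of such lines is odd. After a degeneration to a union of two hypersurfaces, this is enough to define the generic line over the function field of either component. A divisibility theorem for secant lines then allows at most two residual points on each component.

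\paragraph{Conventions}
We put $N=n+1$ and $m=\lceil\log_2N\rceil$, so that $2\leq m\leq n-1$. The field $k$ is algebraically closed, of characteristic $2$, and of infinite transcendence degree over $\mathbb F_2$. We use affine coordinates $z_1,\dots,z_N$ on $\PP^N$, and write $[r]=\{1,\dots,r\}$, $z^I=\prod_{i\in I}z_i$ and $dz_I=\bigwedge_{i\in I}dz_i$. An element of a space of polynomials spanned by monomials is \emph{generic} if its coefficients are algebraically independent over the prime field. Polynomials of degree at most $d$ are viewed as sections of $\cO_{\PP^N}(d)$. If such an $F$ does not vanish identically on a line $\ell$, then $\dv_\ell F$ is its divisor of zeros, which has degree $d$.

\section{An obstruction to maps to conic bundles}\label{sec:obstruction}

We begin with the targets and the hypersurfaces that will appear after reduction modulo $2$.

\begin{definition}
A finitely generated extension $E$ of a field $K$ is a \emph{conic field} if $E=\kappa(Q)$ for an intermediate field $\kappa$ and a regular conic $Q\subset\PP^2_\kappa$. We do not require $Q$ to be smooth over $\kappa$.
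\end{definition}

Function fields of ruled varieties and of conic bundles are conic fields.

\begin{definition}
For $m\leq r\leq n$, let $\cP(d,r)$ be the span of $z_{r+1}$ and of all monomials of degree at most $d$ in which $z_{r+1},\dots,z_N$ have even exponents.
\end{definition}

In this section we fix $d\geq r+6$ and a generic $F\in\cP(d,r)$ with coefficients in $k$. We can write
\begin{equation}\label{eq:F}
F=\gamma z_{r+1}+\sum_{I\subset[r]}z^IG_I^2 ,
\end{equation}
where $\gamma\in k^*$ and the $G_I$ are generic of degree $\lfloor(d-|I|)/2\rfloor$. The affine hypersurface $X=\{F=0\}$ is irreducible by Bertini's theorem \cite[Thm.~6.3]{Jou}. It is smooth, because $\partial F/\partial z_{r+1}=\gamma$. Put $L=k(X)$. The $dz_i$ with $i\neq r+1$ form a basis of $\Omega_{L/k}$, so
\[
\alpha:=dz_1\wedge\dots\wedge dz_r\neq0 .
\]
If $E$ is an extension of $k$ and $\ell\subset\PP^N_E$ is a line, we write $\mu_\ell\colon\ell\to\PP^N_k$ for the projection. If $\trdeg(E/k)=n$ and $\mu_\ell$ is dominant, its degree is $[E(\ell):k(\PP^N)]$.

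\begin{proposition}\label{prop:obstruction}
Let $E\subset L$ be a conic field over $k$ with $b=[L:E]$ finite. Let $\xi\in\PP^N_E$ be the closed point, with residue field $L$, given by the generic point of $X$.
\begin{enumerate}
\item[(i)] We have $b\geq d-r-4$.
\item[(ii)] If $d\geq4r+20$ and $b\leq d$, then $\xi$ lies on a line $\ell\subset\PP^N_E$.
\item[(iii)] If $d\geq2r+9$ and $\xi$ lies on a line $\ell\subset\PP^N_E$, then $\mu_\ell$ is dominant of odd degree.
\end{enumerate}
\end{proposition}

We first recall how conic fields specialize. Let $\cO$ be either $k$ or a complete discrete valuation ring with residue field $k$, and let $K$ be its fraction field. Consider a nontrivial discrete valuation of a finitely generated extension $M/K$ whose ring dominates $\cO$. Its residue field $\bar M$ satisfies
\[
\trdeg(\bar M/k)\leq\trdeg(M/K)+\dim\cO-1 .
\]
The valuation is called \emph{divisorial} if equality holds. Its ring is then essentially of finite type over $\cO$ by Zariski--Abhyankar \cite[Lem.~2.22]{Kol13}, and hence excellent. In particular, the degree of a finite extension of $M$ is the sum, over all extensions of the valuation, of ramification index times residue degree. We call this the \emph{degree formula}. The next lemma restates a result of Chen--Church--Ji--Stapleton.

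\begin{lemma}\label{lem:residue}
Let $E=\kappa(Q)$ be a conic field over $K$, and let $v$ be a divisorial valuation of $E$ that is nontrivial on $\kappa$. Then $\bar E$ is a conic field over $k$.
\end{lemma}

\begin{proof}
Comparing transcendence degrees shows that $v|_\kappa$ is divisorial and that some $t\in E$ has residue transcendental over $\bar\kappa$. Take the projective line with coordinate $t$ over the valuation ring of $\kappa$, and normalize it in $E$. This gives a normal proper model of $Q$ on which $v$ is the valuation of a component of the special fibre. By \cite[Prop.~3.4]{CCJS}, the arithmetic genus of the normalization of this component is at most that of $Q$, so it is zero. The normalization is therefore a conic over its field of constants \cite[Lem.~10.6]{Kol13}.
\end{proof}

Put $s=d-r-3$. The following forms play the role of those in \cite{Kol95}. Instead of resolving the singularities of $X$ at infinity, we express $\alpha$ through logarithmic forms, by a computation in the style of Kato \cite{Kato}.

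\begin{lemma}\label{lem:forms}
Let $M$ be an extension of $L$, and let $v$ be a discrete valuation of $M$, trivial on $k$, with ring $\cO_v$. Let $g\in k[z_1,\dots,z_N]$ and $J\subset[N]$ satisfy $\deg g+|J|\leq s$. Then $g\,\alpha\wedge dz_J$ lies in the image of $\Omega^{\bullet}_{\cO_v/k}\to\Omega^\bullet_{M/k}$.
\end{lemma}

\begin{proof}
Let $\lambda=\max\{0,-v(z_1),\dots,-v(z_N)\}$. The claim is clear if $\lambda=0$. Otherwise the centre of $v$ lies in the hyperplane at infinity. The $2^r\geq N$ generic polynomials $G_I$ have no common zero there. We can therefore fix $I$ with $v(G_I)=-\lambda\deg G_I$, and then
\begin{equation}\label{eq:GI}
v(G_I^2)\leq-(d-|I|-1)\lambda .
\end{equation}
For $0\leq i\leq r$, let $A_i\in L$ be the sum of the terms $z^{I'}G_{I'}^2$ with $I'\cap[i]=I\cap[i]$. Thus $A_0=\gamma z_{r+1}$ and $A_r=z^IG_I^2$. Since $\alpha\neq0$, the monomials $z^{I'}$ are linearly independent over $L^2$, so no $A_i$ is zero.

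Put $B_i=A_{i-1}/z^{I\cap[i-1]}$. Let $g_i=B_i$ if $i\in I$, and $g_i=z_i/B_i$ if $i\notin I$. The element $B_i$ is a polynomial in $z_i,\dots,z_r$ over $L^2$, of degree at most one in each variable. In both cases differentiation gives
\[
\dlog g_i\equiv\frac{A_i}{A_{i-1}}\dlog z_i\pmod{dz_{i+1},\dots,dz_r}.
\]
Taking the wedge product over all $i$, we obtain
\[
\alpha=\frac{\gamma z_{r+1}\,z^{[r]\setminus I}}{G_I^2}\ \dlog g_1\wedge\dots\wedge\dlog g_r .
\]
By \eqref{eq:GI}, the coefficient has valuation at least $(d-r-2)\lambda=(s+1)\lambda$. Since $dz_j=z_j\dlog z_j$, the form $g\,\alpha\wedge dz_J$ is a wedge product of logarithmic differentials times an element of positive valuation. A wedge product of logarithmic differentials has at most a simple pole, and the claim follows.
\end{proof}

Next we restrict these forms to the generic fibre of a fibration in curves. For smooth fibres this idea appears in \cite[Lem.~4.2]{CCJS}. Here the fibre need not be smooth, and its map to the conic need not be separable.

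\begin{lemma}\label{lem:duality}
Let $L'/L$ be a finite separable extension. Let $E\subset L'$ be a conic field over $k$ such that $L'=E(z_1,\dots,z_N)$ is finite over $E$. Put $c=\dim_{L'}\Omega_{L'/E}$, and let $U_j\subset L'$ be the $E$-span of the polynomials of degree at most $j$. Then $U_j\neq L'$ for $0\leq j\leq s-c-2$. Moreover $[L':E]\geq d-r-4$.
\end{lemma}

\begin{proof}
Write $E=\kappa(Q)$. Let $C$ be the regular projective curve over $\kappa$ with function field $L'$, and let $f\colon C\to Q$ be the induced finite morphism. Since $k$ is perfect, $C$ is essentially smooth over $k$. The conormal sequence over $k$ of a projective embedding of $C$ over $\kappa$ is therefore an exact sequence of vector bundles. Its determinant gives
\[
\Omega^n_{C/k}\cong\omega_{C/\kappa}\otimes_\kappa\Omega^{n-1}_{\kappa/k}\cong\omega_{C/\kappa},
\]
where $\omega_{C/\kappa}$ is the dualizing sheaf.

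The field $E$ is generated by two elements over $\kappa$, so $\dim\Omega_{L'/\kappa}\leq c+2$. As $L'/L$ is separable, the $dz_i$ span $\Omega_{L'/k}$, and $\alpha$ remains nonzero over $L'$. Choose a basis of $\Omega_{L'/k}$ consisting of forms coming from $\kappa$ and at most $c+2$ of the $dz_i$. Wedging $\alpha$ with suitable basis elements gives a nonzero $n$-form
\[
\theta=\alpha\wedge dz_J\wedge\beta,\qquad |J|\leq c+2,\quad\beta\in\Omega^\bullet_{\kappa/k}.
\]
By Lemma~\ref{lem:forms}, $g\theta\in H^0(C,\omega_{C/\kappa})$ whenever $\deg g\leq s-c-2$.

Duality for the finite morphism $f$ gives $f_*\omega_{C/\kappa}\cong\mathcal Hom(f_*\cO_C,\omega_{Q/\kappa})$. Under this isomorphism $\theta$ becomes a nonzero $E$-linear map $\tau$ from $L'$ to the generic stalk of $\omega_{Q/\kappa}$. If $g\theta$ is a global section, then $\tau(g)\in H^0(Q,\omega_{Q/\kappa})=0$. This proves the first assertion.

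We have $\dim_EU_1\geq c+1$, because the $dz_i$ span $\Omega_{L'/E}$. Also, the $U_j$ increase strictly until they reach $L'$. If $s-c-2\geq1$, it follows that $[L':E]\geq(c+1)+(s-c-2)=s-1$. Otherwise $[L':E]\geq c+1\geq s-1$. Finally, $s-1=d-r-4$.
\end{proof}

\begin{lemma}\label{lem:sheets}
Let $E$ be a conic field of transcendence degree $n$ over $k$, and let $\ell\subset\PP^N_E$ be a line with $\mu_\ell$ dominant. Let $v$ be an extension to $E(\ell)$ of the valuation $\operatorname{ord}_X$ of $k(\PP^N)$, and assume that its residue field $L'$ is separable over $L$. Then $v$ is the valuation of a closed point of $\ell$ of degree at least $d-r-4$ over $E$. This point maps to the generic point of $X$.
\end{lemma}

\begin{proof}
The valuation $v$ is divisorial over $k$. Suppose that it is nontrivial on $E$. Then $L'$ is a conic field, by Lemma~\ref{lem:residue} applied to $E(\ell)$ with $\kappa=E$. Lemma~\ref{lem:duality}, applied to the subfield $L'\subset L'$, gives $1\geq d-r-4$, which is false. So $v$ is trivial on $E$, and it defines a closed point of $\ell$ over the generic point of $X$. The residue field of this point is $L'=E(z_1,\dots,z_N)$, and Lemma~\ref{lem:duality} bounds its degree.
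\end{proof}

We also need Kneser's theorem for arbitrary field extensions, due to Bachoc--Serra--Z\'emor \cite[Thm.~3]{BSZ}. Let $U$ and $V$ be nonzero finite-dimensional $E$-subspaces of a field $L\supset E$, and let $UV$ be the span of their products. Then either $\dim UV\geq\dim U+\dim V-1$, or $UV$ is stable under multiplication by a field $E'$ with $E\subsetneq E'\subset L$.

\begin{proof}[Proof of Proposition~\ref{prop:obstruction}]
Part (i) is Lemma~\ref{lem:duality} with $L'=L$.

(ii) We keep the notation of that lemma. We have $2^c=[L:EL^2]\leq d$ and $d\geq28$, so $c+2\leq d/4$. Since $s\geq3d/4$, it follows that $U_j\neq L$ for $j\leq\lceil d/2\rceil$.

Suppose that $\dim U_1\geq3$. We claim that $\dim U_{j+1}\geq\dim U_j+2$ whenever $U_{j+1}\neq L$. By Kneser's theorem we may assume that $U_{j+1}=U_jU_1$ is stable under a field $E'\supsetneq E$. If $E'U_j=U_{j+1}$, then $U_{j+2}=E'U_{j+1}=U_{j+1}$, which forces $U_{j+1}=L$. So $E'U_j$ is a proper $E'$-subspace of $U_{j+1}$, and the claim follows. The claim gives $\dim U_{\lceil d/2\rceil}\geq d+1>b$, which is absurd.

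Hence $\dim U_1\leq2$, with equality because $b\geq2$. Write $U_1=E+Eu$ and $z_i=a_i+b_iu$ with $a_i,b_i\in E$. Then $t\mapsto(a_i+b_it)_i$ parametrizes a line through $\xi$.

(iii) Suppose that $\mu_\ell$ is not dominant. Since $\xi$ maps to the generic point of the hypersurface $X$, so does the generic point of $\ell$. We obtain an embedding $\iota\colon L\to\cO_{\ell,\xi}$ whose composite with the residue map is the identity. In particular $\iota^*\alpha\neq0$. By Lemma~\ref{lem:forms}, both $\iota^*\alpha$ and $\iota^*(z_i\alpha)$ are global sections of
\[
\Omega^r_{\ell/k}\cong\big(\Omega^r_{E/k}\otimes\cO_\ell\big)\oplus\big(\Omega^{r-1}_{E/k}\otimes\cO_\ell(-2)\big).
\]
They therefore lie in $\Omega^r_{E/k}$. So every $z_i$ is constant on $\ell$, which is impossible. Thus $\mu_\ell$ is dominant.

Write $\dv_\ell F=\xi+R$. By (i), $\deg R\leq r+4<d-r-4\leq\deg\xi$. So $\xi$ does not occur in $R$, and it defines an extension of $\operatorname{ord}_X$ with ramification index and residue degree one. No point of $R$ has degree at least $d-r-4$. By Lemma~\ref{lem:sheets}, every other extension of $\operatorname{ord}_X$ has inseparable residue field extension, and hence even residue degree. The degree formula shows that $\deg\mu_\ell$ is odd.
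\end{proof}

\section{Secant lines through a generic point}\label{sec:secant}

In this section $G$ is a generic polynomial of degree $\delta$ over $k$, and $Y\subset\PP^N$ is the smooth projective hypersurface that it defines. Let $H\subset\PP^N$ be the hyperplane $z_{m+1}=0$. We study how $G$ can factor on a line through the generic point of $\PP^N$ or of $H$.

\begin{proposition}\label{prop:secant}
Let $T$ be $\PP^N$ or $H$, and let $M$ be a finite extension of $k(T)$. Let $\ell\subset\PP^N_M$ be a line through the $M$-point given by the generic point of $T$. Let $R\leq\dv_\ell G$ be an effective divisor on $\ell$ of degree $e$.
\begin{enumerate}
\item[(i)] If $\delta\geq4$, then $\delta-1$ divides $[M:k(T)]\,e(e-1)$.
\item[(ii)] If $M=k(T)$, then $e\in\{0,1,\delta-1,\delta\}$.
\end{enumerate}
\end{proposition}

The next two lemmas hold for $\delta\geq4$ and any $n\geq2$, so they also apply to $Y\cap H\subset H$. They rest on Deligne's monodromy theorem \cite[\S4.4]{Del}, in the form given in \cite[Thm.~11.4.9]{KS}. It concerns the universal family of smooth hypersurfaces of dimension $n\geq1$ and degree $\delta\geq3$, with $(n,\delta)\neq(2,3)$. In every characteristic, the geometric monodromy on primitive cohomology is Zariski dense in the symplectic group if $n$ is odd, and in the orthogonal group if $n$ is even.

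Let $h$ be the hyperplane class, let $h_1,h_2$ be its two pullbacks to $Y\times Y$, and let $\Delta$ be the diagonal.

\begin{lemma}\label{lem:trace}
Every $n$-cycle $\Gamma$ on $Y\times Y$ satisfies $\Gamma\cdot\Delta\equiv\sum_{i=0}^n\Gamma\cdot h_1^ih_2^{n-i}\pmod{\delta-1}$.
\end{lemma}

\begin{proof}
We use \'etale cohomology with coefficients in $\mathbb Q_3$. The class of $\Gamma$ is that of a cycle defined over a finite extension of the field generated by the coefficients of $G$. It is therefore fixed by an open subgroup of the geometric monodromy group. By Deligne's theorem this subgroup acts absolutely irreducibly on $H^n_{\mathrm{prim}}(Y)$, whose dimension $\rho>1$ is given by
\[
\delta\rho=(\delta-1)^{n+2}+(-1)^n(\delta-1).
\]
Hence $\Gamma$ acts on $H^n_{\mathrm{prim}}(Y)$ by a scalar $\lambda\in\mathbb Q_3$, and on $h^i$ by the scalar $\delta^{-1}\Gamma\cdot h_1^ih_2^{n-i}$. The Lefschetz trace formula reads
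\[
\delta\,\Gamma\cdot\Delta=\sum_{i=0}^n\Gamma\cdot h_1^ih_2^{n-i}+(-1)^n\delta\rho\lambda .
\]
Applying this to the powers of the correspondence $\Gamma$ gives $\delta\rho\lambda^j\in\mathbb Z$ for all $j\geq1$. Thus $\lambda\in\mathbb Z$. Now reduce the formula modulo $\delta-1$.
\end{proof}

Let $q\colon W\to Y\times Y$ be the blow-up of $\Delta$. Its points are the triples $(\ell,y_1,y_2)$, where $\ell$ is a line and $G|_\ell$ vanishes on the divisor $y_1+y_2$ of $\ell$. Let $\pi\colon P=\PP(\mathcal S)\to W$ be the universal line, and let $\mu\colon P\to\PP^N$ be the evaluation map. The following computation is a variant of the double point formula \cite[\S9.3]{Ful}.

\begin{lemma}\label{lem:order}
The degree over $\PP^N$ of every $N$-cycle on $P$ is divisible by $\delta-1$.
\end{lemma}

\begin{proof}
Such a cycle is rationally equivalent to $\pi^*\Gamma+\mu^*h\cdot\pi^*\Gamma'$, where $\Gamma$ is an $n$-cycle on $W$. Since $h^{N+1}=0$, its degree over $\PP^N$ is $\sigma\cdot\Gamma$, where $\sigma=\pi_*\mu^*h^N$.

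Let $j\colon D\to W$ be the exceptional divisor and put $\zeta=-D|_D$. The Chern roots of $\mathcal S^\vee$ are $h_1$ and $h_2-D$, and both $h_1$ and $h_2$ restrict to $h$ on $D$. Hence
\[
\sigma=\sum_{i=0}^nh_1^i(h_2-D)^{n-i}
=\sum_{i=0}^nh_1^ih_2^{n-i}-j_*\sum_{i=0}^{n-1}\binom{n+1}{i}h^i\zeta^{n-1-i}.
\]
By \cite[Prop.~6.7]{Ful} we have $q^*\Delta=j_*\sum_{i=0}^{n-1}c_i(T_Y)\zeta^{n-1-i}$. Moreover
\[
c(T_Y)=(1+h)^{n+2}(1+\delta h)^{-1}\equiv(1+h)^{n+1}\pmod{\delta-1}.
\]
So $\sigma\equiv q^*\big(\sum_ih_1^ih_2^{n-i}-\Delta\big)$ modulo $\delta-1$. We conclude by applying Lemma~\ref{lem:trace} to $q_*\Gamma$.
\end{proof}

We will specialize generic polynomials several times, always in the following way. Let $\Phi$ be a generic element of a space of polynomials, and let $\bar\Phi$ be any element of that space with coefficients in $k$. Let $\cO$ be the ring of Witt vectors of $k$ if $\Phi$ is defined in characteristic zero, and let $\cO=k[[t]]$ otherwise. Let $K$ be its fraction field. Then $\bar\Phi$ has a generic lift to $\cO$. Any finite collection of varieties and rational maps attached to $\Phi$ is defined over a finitely generated field. That field embeds into $\bar K$ in such a way that $\Phi$ becomes the chosen lift. After base change and a finite extension of $\cO$, we may therefore assume that these data are defined over $K$ and that $\Phi$ reduces to $\bar\Phi$. Conic fields remain conic fields, since a regular conic as above is essentially smooth over the algebraically closed ground field. We call this \emph{specializing $\Phi$ to $\bar\Phi$}. The same applies to a pair of polynomials with jointly independent coefficients.

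A line $\ell$ over a discretely valued field extends over the valuation ring, and we write $\bar\ell$ for its special fibre. An effective divisor $R$ on $\ell$ specializes to an effective divisor $\bar R$ on $\bar\ell$ of the same degree. If $\bar\Phi$ does not vanish identically on $\bar\ell$, then $\dv_\ell\Phi$ specializes to $\dv_{\bar\ell}\bar\Phi$.

\begin{proof}[Proof of Proposition~\ref{prop:secant}]
(i) Let $\eta$ be the generic point of $T$. The scheme of ordered pairs $(y_1,y_2)$ with $y_1+y_2\leq R$ is finite of degree $e(e-1)$ over $M$. Each of its points gives a point of the fibre $\mu^{-1}(\eta)$. It therefore suffices to show that every closed point of $\mu^{-1}(\eta)$ has degree divisible by $\delta-1$. For $T=\PP^N$ this is Lemma~\ref{lem:order}.

Let $T=H$, and let $\Xi\subset P$ be the closure of such a point. If its line lies in $H$, apply Lemma~\ref{lem:order} to $Y\cap H\subset H$. Otherwise $\Xi$ maps birationally to the $n$-dimensional variety $\Gamma=\pi(\Xi)$, and
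\[
\mu^*H\cdot\pi^{-1}(\Gamma)=\Xi+\Xi' .
\]
Here each component of $\Xi'$ is the preimage of a divisor of $\Gamma$, so it is a union of lines contained in $H$. The projection formula gives
\[
\deg(\pi^{-1}(\Gamma)/\PP^N)=\deg(\Xi/H)+\deg(\Xi'/H).
\]
The first and last terms are divisible by $\delta-1$ by the two cases already treated. Hence so is $\deg(\Xi/H)$.

(ii) We use induction on $\delta$. There is nothing to prove for $\delta\leq3$. For $\delta\geq4$, specialize $G$ to a generic polynomial $G'$ of degree $\delta-1$, so that $Y$ degenerates to the union of $\{G'=0\}$ and the hyperplane at infinity. Specialize $\ell$ and $R$ along the Gauss valuation of $K(T)$, whose residue field is $k(T)$. After removing at most one rational point from $\bar R$, we can apply the induction hypothesis to $G'$. This gives $e\leq2$ or $e\geq\delta-2$. The value $e=2$ is excluded by (i). So is the value $e=\delta-2$, by (i) applied to $\dv_\ell G-R$.
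\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:log}}

We use the specialization results of \cite[Thm.~1.1]{CS} and \cite[Prop.~3.6]{CCJS} in the following form.

\begin{lemma}\label{lem:special}
Let $\cO$ be a complete discrete valuation ring with fraction field $K$ and residue field $k$. Let $\Phi\in\cO[z_1,\dots,z_N]$ be irreducible over $K$, with nonzero reduction $\bar\Phi$, and let $L$ be the function field of $\{\Phi=0\}$. Let $X'$ be a component of $\{\bar\Phi=0\}$ of multiplicity one. Then the local ring of $\{\Phi=0\}\subset\mathbb A^N_\cO$ at the generic point of $X'$ is a discrete valuation ring of $L$ with residue field $k(X')$. If $E\subset L$ is a conic field over $K$ of finite index, then its residue field $\bar E$ is a conic field over $k$, and $[k(X'):\bar E]\leq[L:E]$.
\end{lemma}

\begin{proof}
The maximal ideal of the local ring is generated by a uniformizer of $\cO$, which gives the first assertion. A residue degree is at most the degree of the field extension, which gives the inequality. In particular $\trdeg(\bar E/k)=n$. So the valuation is divisorial on $E$, and Lemma~\ref{lem:residue} applies.
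\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
We may assume that $d\geq m+6$. Specialize the equation of $X_d$ to a generic element of $\cP(d,m)$. Lemma~\ref{lem:special} and Proposition~\ref{prop:obstruction}(i) give $irr_{con}(X_d)\geq d-m-4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $d_0=2\lfloor d/2\rfloor\geq4m+28$. Specialize the equation of $X_d$ to a generic $F\in\cP(d_0,m+1)$, and let $L$ be the function field of $\{F=0\}$ over $k$. By Lemma~\ref{lem:special} there is a conic field $E\subset L$ of index $b\leq irr_{con}(X_d)\leq d_0$. Put $e=d_0-b$. We will show that $e\leq4$, and that $e\leq2$ if $d_0\equiv2\pmod{16}$. This proves the theorem.

By Proposition~\ref{prop:obstruction}, the point $\xi$ lies on a line $\ell\subset\PP^N_E$ such that $\mu_\ell$ is dominant of odd degree, and
\begin{equation}\label{eq:residual}
\dv_\ell F=\xi+R,\qquad\deg R=e\leq m+5 .
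\end{equation}

\emph{Step 1: degeneration to two components.} Write $d_0=d_1+d_2$ with $d_1,d_2$ even and at least $2m+14$. Let $(F_1,F_2)\in\cP(d_1,m)\times\cP(d_2,m)$ be a generic pair, and put $X_i=\{F_i=0\}$. The variables $z_{m+2},\dots,z_N$ occur in $F_1F_2$ with even exponents only. Hence $F_1F_2\in\cP(d_0,m+1)$, and we can specialize $F$ to $F_1F_2$.

By Lemma~\ref{lem:special}, the components $X_1$ and $X_2$ define valuations $v_1$ and $v_2$ of $L$. We specialize $E$, $\ell$, $\xi$ and $R$ along $v_1|_E$. Then $\bar E\subset k(X_1)$ is a conic field of finite index, and $\bar\ell$ contains the point given by the generic point of $X_1$. By Proposition~\ref{prop:obstruction}(iii) for $X_1$, the map $\mu_{\bar\ell}$ is dominant of odd degree. In particular $F_1F_2$ does not vanish identically on $\bar\ell$, and
\begin{equation}\label{eq:limit}
\dv_{\bar\ell}F_1+\dv_{\bar\ell}F_2=\bar\xi+\bar R .
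\end{equation}

\emph{Step 2: the line $\bar\ell$ is also defined over $k(X_2)$.} Since $\deg\mu_{\bar\ell}$ is odd, the degree formula gives an extension of $\operatorname{ord}_{X_2}$ to $\bar E(\bar\ell)$ of odd residue degree. Its residue field is then separable over $k(X_2)$. By Lemma~\ref{lem:sheets} for $X_2$, it comes from a closed point $\xi_2\in\bar\ell$ over the generic point of $X_2$, and
\[
\deg\xi_2\geq d_2-m-4>m+5\geq\deg\bar R .
\]
So $\xi_2$ does not occur in $\bar R$. By \eqref{eq:limit} it occurs in $\bar\xi$, that is, it lies in the closure of $\xi$ over the valuation ring of $v_1|_E$.

The local ring of this closure at $\xi_2$ is a subring of $L$. It dominates the valuation ring of $v_2$, because $\xi_2$ maps to the generic point of $X_2$. Valuation rings are maximal for domination, so the two rings are equal. Thus the residue field of $\xi_2$ is $k(X_2)$.

We have shown that for both $i=1$ and $i=2$ there is an embedding $\bar E\subset k(X_i)$ such that the base change of $\bar\ell$ passes through the $k(X_i)$-point given by the generic point of $X_i$.

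\emph{Step 3: the bound $e\leq4$.} By \eqref{eq:limit} we can write $\bar R=R_1+R_2$ with $0\leq R_i\leq\dv_{\bar\ell}F_i$. By Step 2 the roles of the two components are symmetric, so it is enough to prove that $\deg R_1\leq2$.

View $\bar\ell$ and $R_1$ over $k(X_2)$. Let $G$ be generic of degree $\delta=d_1/2\geq m+7$, and specialize the pair $(F_1,F_2)$ to $(G^2,z_{m+1})$. By Lemma~\ref{lem:special}, the function field of $X_2$ acquires a discrete valuation with residue field $k(H)$. Along it, $\bar\ell$ specializes to a line $\ell_0$ over $k(H)$ through the generic point of $H$. The polynomial $G$ does not vanish at that point, so $\bar R_1\leq2\dv_{\ell_0}G$. Put $R'=\min\{\bar R_1,\dv_{\ell_0}G\}$. Then
\[
\bar R_1\leq2R'\qquad\text{and}\qquad\deg R'\leq m+5\leq\delta-2 .
\]
Proposition~\ref{prop:secant}(ii) gives $\deg R'\leq1$. Hence $\deg R_1\leq2$.

\emph{Step 4: the case $d_0\equiv2\pmod{16}$.} Suppose that $e\in\{3,4\}$, and return to \eqref{eq:residual}. The field $M=E(\ell)$ has odd degree over $k(\PP^N)$, and the line $\ell_M$ passes through the generic point of $\PP^N$. Specialize $F$ to $G^2$, where now $G$ is generic of degree $\delta=d_0/2$. By the degree formula, the Gauss valuation of $K(\PP^N)$ has an extension to $M$ whose residue field $\bar M$ has odd degree over $k(\PP^N)$.

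Along this extension $\ell_M$ specializes to a line $\ell_0$ over $\bar M$ through the generic point of $\PP^N$, and $R$ specializes to a divisor $R_0\leq2\dv_{\ell_0}G$. The divisor $\min\{R_0,\dv_{\ell_0}G\}$ has degree $e'\in\{2,3,4\}$. Since $8$ divides $\delta-1$, Proposition~\ref{prop:secant}(i) shows that $8$ divides $e'(e'-1)\in\{2,6,12\}$. This is a contradiction, so $e\leq2$.
\end{proof}

\end{document}
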